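\documentclass[letterpaper]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle#1\rangle}
\allowdisplaybreaks

\begin{document}

\title[Scattering in critical $L^q$ Sobolev spaces]{Scattering for the intercritical nonlinear wave equation\\ in critical $L^q$ Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global existence and scattering for the defocusing wave equation on $\R^3$ with power $3<p<5$, for data of any size and without symmetry in the scale-invariant Sobolev spaces based on $L^q$, $1<q<\frac{2(p-1)}{p+1}$.
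\end{abstract}

\maketitle

\section{Introduction}

We study large solutions of the \emph{defocusing intercritical nonlinear wave equation}
\begin{equation}\label{NLW}\tag{NLW}
\begin{cases}
\partial_t^2u-\Delta u+|u|^{p-1}u=0\\
(u,\partial_tu)|_{t=0}=(u_0,u_1),
\end{cases}
\end{equation}
where $u:\R\times\R^3\to\R$ and $3<p<5$.

Set $a=\frac2{p-1}$. The rescaling $u\mapsto\lambda^au(\lambda t,\lambda x)$ preserves the equation and the norm of each of the spaces
\begin{equation}\label{sobolev}
\dot W^{\frac3q-a,q}\times\dot W^{\frac3q-a-1,q}(\R^3),\qquad 1<q\le2.
\end{equation}
These spaces increase with $q$. The largest is $\cH=\dot H^{s_c}\times\dot H^{s_c-1}$, where $s_c=\frac32-a$. No known conservation law controls any of their norms.

The equation is locally well-posed in $\cH$, and small solutions scatter \cite{LS}. It is conjectured that every solution scatters. Dodson, Lawrie, Mendelson, and Murphy \cite{DLMM} proved this under the assumption that the $\cH$ norm remains bounded, and Dodson \cite{D-radial} proved it for radial data; see \cite{D-cubic,D-high} for the radial cubic equation and for higher dimensions.

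Without symmetry, the classical scattering theorems go back to Strauss \cite{Strauss} and require finite weighted energy; see \cite{Yang} for their history. The work closest to ours is that of Dodson \cite{D-nonradial}. It extends his Besov space theory for the radial cubic equation \cite{D-besov} to $3<p<5$ and to nonradial data in $\dot B^{3-a}_{1,1}\times\dot B^{2-a}_{1,1}$. We claim no novelty for existence or scattering in that space. It is scale-invariant, but it is strictly smaller than every space in \eqref{sobolev}. To our knowledge, even global existence for general data has been open in each of the spaces \eqref{sobolev}.

We solve this problem for an interval of exponents $q$, and in slightly larger spaces. For $1\le q\le 2$, let $\B_q=\dot B^{3/q-a}_{q,2}\times\dot B^{3/q-a-1}_{q,2}$ be the space of pairs in $\cH$ for which
\[
\|(u_0,u_1)\|_{\B_q}=\Big\|N^{\frac3q-a}\|P_Nu_0\|_{L^q}+N^{\frac3q-a-1}\|P_Nu_1\|_{L^q}\Big\|_{\ell^2_N}<\infty.
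\]
For $q>1$, the square function estimate shows that $\B_q$ contains \eqref{sobolev}.

\begin{theorem}\label{main}
Fix $3<p<5$ and $1\le q<\frac{2(p-1)}{p+1}$. For every $(u_0,u_1)\in\B_q$ there is a unique global solution $u$ to \eqref{NLW}. It satisfies $(u,\partial_tu)\in C_t\cH$ and
\begin{equation}\label{main/bound}
\|(u,\partial_tu)\|_{L_t^\infty\cH}+\|u\|_{L^{2(p-1)}_{t,x}(\R\times\R^3)}+\sup_{t\ne0}|t|^a\|u(t)\|_{L^\infty}\le C\big(\|(u_0,u_1)\|_{\B_q}\big).
\end{equation}
Moreover, there are free waves $u^\pm$ with data in $\cH$ such that
\[
\lim_{t\to\pm\infty}\big\|(u-u^\pm,\partial_tu-\partial_tu^\pm)(t)\big\|_{\cH}=0.
\]
\end{theorem}

The data may have infinite energy and need not be localized about any point. For example, one may take $u_1=0$ and $u_0=\sum_{j\in\Z}\jb{j}^{-1}2^{ja}f(2^j(x-x_j))$, where the centers $x_j$ are arbitrary and $f\neq0$ is a real Schwartz function with Fourier support in $\{1<|\xi|<\frac32\}$. This $u_0$ lies neither in $\dot B^{3-a}_{1,1}$ nor in $\dot H^s$ for any $s\ne s_c$.

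The conjecture itself is the case $q=2$, and we do not prove it. Our range of $q$ is the one in which the dispersive estimate makes free waves bounded for $t\neq0$.

When the data also lie in the space required by the linear $L^\infty$ estimate, the solution decays at the linear rate.

\begin{theorem}\label{decay}
In the setting of Theorem \ref{main}, suppose also that $(u_0,u_1)\in\dot B^2_{1,1}\times\dot B^1_{1,1}$. Then for all $t\ne0$,
\[
\|u(t)\|_{L^\infty}\le C\big(\|(u_0,u_1)\|_{\B_q}\big)|t|^{-1}\Big[\|u_0\|_{\dot B^2_{1,1}}+\|u_1\|_{\dot B^1_{1,1}}\Big].
\]
\end{theorem}

Our starting point is Kowalski's proof of dispersive decay for the energy-critical equation \cite{K}, which builds on \cite{FKVZ}. There, each dyadic piece of the solution carries the weight $\jb{tN}$ from the frequency-localized dispersive estimate. The Duhamel integral is divided into early and late times, and the frequencies are recombined by Schur's test. That argument takes global spacetime bounds as input, whereas we apply it before any are known. It produces a small global solution $v$ that carries the singularities and tails of the data, and it describes $v$ as a superposition of frequency-localized waves. The remainder $w=u-v$ has compact support and finite conformal energy. Splitting off a dispersive part in this way is the strategy of \cite{D-besov}.

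The difficulty is the term linear in $v$ in the energy identity for $w$. Following Oh and Pocovnicu \cite{OP}, one can integrate this term by parts, and following Sun and Xia \cite{SX}, one can cut the nonlinearity at a height depending on the frequency. This requires about $1-a$ derivatives of $v$ in $L^\infty$, and the dispersive estimate provides fewer as soon as $q>1$.

The new ingredient, Lemma \ref{waves}, recovers this loss. A wave of frequency $N$ emitted from a point lives within distance $N^{-1}$ of a light cone. To leading order, the conformal vector field acts on it through the same weight that appears in the conformal flux across that cone. The flux of $w$ therefore controls the error, with the gain of a full power of the frequency.

\subsection*{Notation and Preliminaries}

Implicit constants depend only on $p$ and $q$. We write $\jb{x}=1+|x|$, $\Box=\partial_t^2-\Delta$, $F(u)=|u|^{p-1}u$, and $G(u)=\frac1{p+1}|u|^{p+1}$. By time reversal, we consider only $t\ge0$.

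Let $\varphi:\R\to[0,1]$ be smooth and even, equal to $1$ on $[-1,1]$, and supported in $[-2,2]$. For $N\in2^\Z$, set $P_{\le N}=\varphi(|\nabla|/N)$ and $P_N=P_{\le N}-P_{\le N/2}$. We abbreviate $f_N=P_Nf$ and $f_{\le N}=P_{\le N}f$.

By the Bernstein inequalities, $\B_q$ increases with $q$, so we may assume $q>1$. We fix
\[
\alpha=\tfrac2q-1,\qquad\eps=1-\alpha,\qquad\sigma=\tfrac3q-a-1,\qquad\delta=\tfrac14(\alpha-a).
\]
Our hypotheses say that $\frac12<a<\alpha<1$. Compactly supported smooth pairs are dense in $\B_q$: truncate to finitely many frequencies, and then use $W^{3,q}\subset\dot B^s_{q,2}$ for $0<s<3$.

Let $S(t)(u_0,u_1)=\cos(t|\nabla|)u_0+W(t)u_1$, where
\begin{equation}\label{kirchhoff}
W(t)f(x)=\tfrac{\sin(t|\nabla|)}{|\nabla|}f(x)=\frac t{4\pi}\int_{S^2}f(x+t\omega)\,d\omega .
\end{equation}
For an interval $I\subset[0,\infty)$, we write $\D_IH(t)=\int_{I\cap[0,t]}W(t-s)H(s)\,ds$. A \emph{solution} is a function that belongs to $L^{2(p-1)}_{t,x}$ on compact time intervals and satisfies $u=S(t)(u_0,u_1)-\D_{[0,\infty)}F(u)$. We let
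\[
u^T=S(t)(u_0,u_1)-\D_{[0,T]}F(u)
\]
denote the solution on $[0,T]$, continued afterwards as a free wave.

Strichartz's inequality \cite{Str} states that $\|\D_IH\|_{L^4_{t,x}}\lesssim\|H\|_{L^{4/3}_{t,x}}$. By finite speed of propagation and H\"older's inequality, on every solid backward light cone $\Gamma\subset\{t\ge0\}$ we have
\begin{equation}\label{lipschitz}
\|\D_I[F(u)-F(v)]\|_{L^4(\Gamma)}\lesssim\big\||u|+|v|\big\|_{L^{2(p-1)}_{t,x}(I)}^{p-1}\|u-v\|_{L^4(\Gamma\cap\{t\in I\})}.
\end{equation}
Subdividing time, we see that solutions are unique, both globally and within each such cone.

\section{Dispersive Bounds}

We begin with the linear estimates. Let $U_N(t)=\beta(|\nabla|/N)e^{\pm it|\nabla|}$, where $\beta\in C_c^\infty((0,\infty))$ is fixed. Both $P_NS(t)(u_0,u_1)$ and $P_NW(t)H$ are finite sums of terms $N^{-1}U_N(t)f$, with $f$ equal to $NP_Nu_0$, $P_Nu_1$, or $P_NH$.

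\begin{lemma}[Linear estimates]\label{linear}
For $t\ge0$, the kernel $k$ of $U_N(t)$ satisfies
\begin{equation}\label{kernel}
|k|+N^{-1}|\nabla_{t,x}k|\lesssim\frac{N^3}{\jb{tN}\jb{N(t-|x|)}^{10}},\qquad
\big|\big(\nabla+\tfrac x{|x|}\partial_t\big)k\big|\lesssim\frac{N^4}{\jb{tN}^2}.
\end{equation}
For $1\le r\le2$ and $R\ge N^{-1}$,
\begin{gather}
\jb{tN}^{1-\frac2r}\|U_N(t)f\|_{L^r}+N^{-\frac3r}\jb{tN}^{\frac2r-1}\|U_N(t)f\|_{L^\infty}\lesssim\|f\|_{L^r},\label{dispersive}\\
\|U_N(t)f\|_{L^2_tL^\infty_x([0,2R])}\lesssim N\log^{\frac12}(2NR)\|f\|_{L^2}.\label{endpoint}
\end{gather}
\end{lemma}

\begin{proof}
Integrating in polar coordinates gives
\[
k(t,x)=N^2|x|^{-1}\big[\Phi(N(t-|x|))-\Phi(N(t+|x|))\big]
\]
for a Schwartz function $\Phi$. This yields the first bound in \eqref{kernel}, which implies the second when $|x|\le t/2$ or $tN\le1$. In the remaining region, use that $\partial_{|x|}+\partial_t$ annihilates $\Phi(N(t-|x|))$. Estimate \eqref{dispersive} follows from \eqref{kernel} when $r=1$, from Plancherel and Bernstein when $r=2$, and by interpolation in general. Finally, \eqref{endpoint} follows from a $TT^*$ argument, because $\int_{|t|\le2R}N^3\jb{tN}^{-1}dt\lesssim N^2\log(2NR)$.
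\end{proof}

To a function $u=S(t)(u_0,u_1)+\D_{[0,\infty)}H$ we associate the measures
\begin{equation}\label{measure}
d\nu_N=N^\sigma\Big[\big(N\|P_Nu_0\|_{L^q}+\|P_Nu_1\|_{L^q}\big)\delta_{s=0}+\|H_N(s)\|_{L^q}\,ds\Big]
\end{equation}
on $[0,\infty)$, which record the strength of its sources. By \eqref{dispersive},
\begin{equation}\label{gradient}
\|u_N\|_{L^\infty_{t,x}}+N^{-1}\|\nabla_{t,x}u_N\|_{L^\infty_{t,x}}\lesssim N^a\nu_N([0,\infty)).
\end{equation}

Our bootstrap norm is modeled on that of \cite{K}. For $u=\sum_Nu_N$ on $(0,\infty)\times\R^3$, let
\[
c_N(u)=N^{-a}\sup_{t>0}\Big[N^{\frac3q}\jb{tN}^{-\alpha}\|u_N(t)\|_{L^q}+\jb{tN}^{\alpha}\|u_N(t)\|_{L^\infty}\Big],\qquad\|u\|_X=\|c_N(u)\|_{\ell^2_N}.
\]
By \eqref{dispersive}, $\|S(t)(u_0,u_1)\|_X\lesssim\|(u_0,u_1)\|_{\B_q}$. The growth of this norm will be governed by
\[
g_u(t)=\sup_{M\in2^\Z}\big(t+M^{-1}\big)\|u_{\le M}(t)\|_{L^\infty}^{p-1},\qquad\|u\|_{Z(I)}^{p-1}=\int_Ig_u(t)\,dt.
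\]

\begin{lemma}\label{embedding}
For $u\in X$ there is a function $b$ with $\|b\|_{L^r(dt/t)}\lesssim\|u\|_X$ for $2\le r\le\infty$ and
\begin{equation}\label{g}
t\|u(t)\|_{L^\infty}^{p-1}\le g_u(t)\lesssim t^{-1}b(t)^{p-1}.
\end{equation}
Moreover,
\begin{equation}\label{embed}
\|u\|_{Z([0,\infty))}+\|u\|_{L^{2(p-1)}_{t,x}}+\sup_{t>0}t^a\|u(t)\|_{L^\infty}+\|F(u)\|^{1/p}_{L^1_t\dot H^{s_c-1}}\lesssim\|u\|_X.
\end{equation}
\end{lemma}

\begin{proof}
Let $b(t)=\sum_N\min\{tN,(tN)^{-1}\}^\delta c_N(u)$. Its $L^r(dt/t)$ bounds follow from Schur's test. Interpolating between $L^q$ and $L^\infty$,
\[
\|u_N(t)\|_{L^r}\le c_N(u)N^{a-\frac3r}\jb{tN}^{-\alpha+\frac{4-2q}r}.
\]
Take $r=\frac{3p}{1+a}$, $2(p-1)$, or $\infty$. Then $a-\frac3r$ equals $\frac1p$, $\frac1{2(p-1)}$, or $a$, and so exceeds $\delta$. Since also $\alpha-a+\frac{2q-1}r>\delta$, we obtain
\[
\sum_N\|u_N(t)\|_{L^r}\lesssim t^{\frac3r-a}b(t).
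\]
For $M\le t^{-1}$ we also have $M^{-a/2}\|u_{\le M}(t)\|_{L^\infty}\le\sum_{N\le M}N^{a/2}c_N(u)\le t^{-a/2}b(t)$. As $a(p-1)=2$, these bounds give \eqref{g}. Together with the Sobolev embedding $L^{3/(1+a)}\subset\dot H^{s_c-1}$, they also give \eqref{embed}.
\end{proof}

Since $F$ is not a polynomial, we use Meyer's telescoping decomposition \cite{Meyer}. For $u,f\in X$ and $t>0$, define
\[
\V_uf=\sum_MV_Mf_M,\qquad V_M=\int_0^1F'(u_{\le M/2}+\theta u_M)\,d\theta.
\]
Then $F(u)=\V_uu$.

\begin{proposition}[Nonlinear estimates]\label{nonlinear}
Let $u,f\in X$. For $1\le r\le\infty$ and $s>0$,
\begin{align}
\|P_N\V_uf(s)\|_{L^r}&\lesssim g_u(s)\sum_M\min\big\{1,\tfrac{M^2}{N^2}\big\}\frac M{\jb{sM}}\|f_M(s)\|_{L^r},\label{para}\\
N^\sigma\|P_N\V_uf(s)\|_{L^q}&\lesssim g_u(s)\jb{sN}^{-\eps}\sum_M\min\big\{\tfrac MN,\tfrac NM\big\}^{\frac12}c_M(f).\label{source}
\end{align}
For every interval $I\subset[0,\infty)$,
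\begin{equation}\label{duhamel}
\|\D_I\V_uf\|_X\lesssim\|u\|_{Z(I)}^{p-1}\|f\|_X.
\end{equation}
\end{proposition}

\begin{proof}
As $p>3$, we have $F'\in C^2$. The chain rule and Bernstein's inequality give, for $j=0,1,2$,
\[
\|\nabla^jV_M(s)\|_{L^\infty}\lesssim M^j\|u_{\le M}(s)\|_{L^\infty}^{p-1}\le M^j\frac M{\jb{sM}}g_u(s).
\]
Using $\|P_Nh\|_{L^r}\lesssim N^{-2}\|\nabla^2h\|_{L^r}$ when $M<N$, we obtain \eqref{para}. With $r=q$, it bounds the left side of \eqref{source} by
\[
g_u(s)\sum_M\min\big\{1,\tfrac{M^2}{N^2}\big\}\big(\tfrac NM\big)^\sigma\jb{sM}^{-\eps}c_M(f).
\]
Now $\jb{sM}^{-\eps}\le\jb{sN}^{-\eps}\max\{1,N/M\}^\eps$. Since $\sigma>\frac12$ and $2-\sigma-\eps=a+\frac\eps2>\frac12$, this proves \eqref{source}.

We turn to \eqref{duhamel}. By \eqref{dispersive}, the $L^q$ part of $c_N(\D_I\V_uf)$ is $\lesssim N^\sigma\int_I\|P_N\V_uf\|_{L^q}\,ds$. By Bernstein's inequality, so is the $L^\infty$ part at times $t\le N^{-1}$.

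For $t>N^{-1}$, we split the Duhamel integral at $t/2$. At early times $t-s\sim t$, and \eqref{dispersive} gives the same bound again. At late times, \eqref{kirchhoff} shows that $W(t-s)$ has norm at most $s$ on $L^\infty$. By \eqref{para} with $r=\infty$, the late times contribute at most a multiple of
\[
\int_{I\cap[t/2,t]}g_u(s)\sum_M\min\big\{1,\tfrac{M^2}{N^2}\big\}\big(\tfrac MN\big)^a\frac{\jb{sN}^\alpha}{\jb{sM}^\alpha}c_M(f)\,ds
\lesssim\|u\|_{Z(I)}^{p-1}\sum_M\min\big\{\tfrac MN,\tfrac NM\big\}^{\alpha-a}c_M(f),
\]
where we used $sN\ge\frac12$. Because $\alpha>a$, Schur's test and \eqref{source} complete the proof.
\end{proof}

\begin{lemma}[Local theory]\label{local}\leavevmode
\begin{enumerate}
\item Suppose that $\|\bar u\|_X\le A$ and $\|\bar u\|_{Z(I)}+\|\bar u\|_{L^{2(p-1)}_{t,x}(I)}\le\kappa$, where $\kappa$ is sufficiently small depending on $A$. Then there is $u\in X$ with $u=\bar u-\D_IF(u)$ and $\|u-\bar u\|_X\le\kappa$.
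\item Let $u$ be a solution on $[0,T)$, $T\le\infty$, with $u^{T'}\in X$ for all $T'<T$. If $\|u\|_{Z([0,T))}\le L$, then $\|u^T\|_X\le C(L)\|(u_0,u_1)\|_{\B_q}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On the ball $\|u-\bar u\|_X\le\kappa$, estimates \eqref{embed} and \eqref{duhamel} give $\|\D_IF(u)\|_X\lesssim\kappa^{p-1}(A+\kappa)$. Hence the Picard iterates stay in this ball. By \eqref{lipschitz}, they converge in $L^4(\Gamma)$ for every cone $\Gamma$. The limit solves the equation, and it lies in the ball by Fatou's lemma.

(2) Divide $[0,T)$ into $J(L)$ intervals $I_j=[T_{j-1},T_j)$ on which the $Z$ norm is small. By \eqref{duhamel},
\[
\|u^{T'}\|_X\le\|u^{T_{j-1}}\|_X+\tfrac12\|u^{T'}\|_X\qquad\text{for }T'\in I_j.
\]
Let $T'\to T_j$ and iterate.
\end{proof}

In particular, data that are small in $\B_q$ have global solutions with $\|u\|_X\lesssim\|(u_0,u_1)\|_{\B_q}$. For general data, there is a maximal $T^*>0$ such that the solution exists on $[0,T^*)$ with $u^T\in X$ for all $T<T^*$. If $\|u\|_{Z([0,T^*))}<\infty$, then $T^*=\infty$ and $u\in X$. Indeed, part (2) gives $u^{T^*}\in X$, and if $T^*$ were finite, part (1) with $\bar u=u^{T^*}$ would extend the solution.

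\section{The Conformal Energy}\label{conformal}

Fix data in $\B_q$, and let $u$ be the solution on $[0,T^*)$. Let $\eta>0$ be a small parameter depending only on $p$ and $q$. Constants written $C_*$ may depend on $u$ and on the choices below, but not on time.

Choose $(w_0,w_1)\in C_c^\infty\times C_c^\infty$ within $\eta$ of $(u_0,u_1)$ in $\B_q$. After a dyadic rescaling, this pair is supported in the unit ball. Choose $t_0>0$ such that $2t_0<\min\{1,T^*\}$ and $\|u\|_{Z([0,t_0])}^{p-1}\|u^{t_0}\|_X\le\eta$. By \eqref{duhamel} and Lemma \ref{local}, there is a global solution of
\[
v=S(t)(u_0-w_0,u_1-w_1)-\D_{[0,t_0]}F(u)-\D_{[t_0,\infty)}F(v)
\]
with $\|v\|_X\lesssim\eta$. By \eqref{g} and \eqref{source}, $v$ and its measures \eqref{measure} satisfy
\begin{equation}\label{v}
\|v(t)\|_{L^\infty}\lesssim\eta t^{-a},\qquad\nu_N([0,\infty))\lesssim\eta,\qquad\nu_N([\tfrac T2,2T])\lesssim\eta\jb{TN}^{-\eps}\quad\text{for }T\ge2t_0.
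\end{equation}

The remainder $w=u-v$ satisfies
\begin{equation}\label{w}
w=S(t)(w_0,w_1)-\D_{[t_0,\infty)}\big[F(v+w)-F(v)\big].
\end{equation}
By \eqref{lipschitz}, it is supported in $|x|\le t+1$. On compact subintervals of $[t_0,T^*)$, both $u$ and $v$ are bounded and continuous. Hence $w$ is continuous there, $\Box w$ is bounded, and $(w,\partial_tw)\in C_t(H^1\times L^2)$.

The goal of this section is the following bound on backward light cones.

\begin{proposition}[Flux bound]\label{flux}
There is $C=C(p,q)$ such that, for $\eta$ sufficiently small, $2t_0\le t<T^*$, and $x\in\R^3$,
\[
\int_0^{t-2t_0}\!\!\int_{S^2}\big|x+(t+2)\omega\big|^2\,|w(t-r,x+r\omega)|^{p+1}\,r^2\,d\omega\,dr\le C_*(t+2)^{C\eta}.
\]
\end{proposition}

We use the classical conformal multiplier; see \cite{Strauss}. Write $\tau=t+2$, and set
\[
K=K^0\partial_t+\vec K\cdot\nabla,\qquad K^0=\tau^2+|x|^2,\qquad\vec K=2\tau x,\qquad\tilde Kw=Kw+2\tau w.
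\]
Let $\rho=\tau^2-|x|^2$, which is positive on the support of $w$. Put $\psi=\rho w$ and $Q=\psi_t^2-|\nabla\psi|^2$. Since $K\rho=2\tau\rho$ and $\Box\rho^{-1}=0$, we have
\[
\tilde Kw=\rho^{-1}K\psi,\qquad\rho^{-1}\Box w=\partial_t(\rho^{-2}\psi_t)-\nabla\cdot(\rho^{-2}\nabla\psi).
\]
Using $\operatorname{div}_{t,x}K=8\tau$, a direct computation gives
\begin{equation}\label{identity}
\tilde Kw\,\big(\Box w+F(w)\big)=\partial_te+\nabla\cdot j+2(p-3)\tau G(w),
\end{equation}
where
\[
e=\rho^{-2}\big[\psi_tK\psi-\tfrac12QK^0\big]+G(w)K^0,\qquad j=\rho^{-2}\big[-\nabla\psi\,K\psi-\tfrac12Q\vec K\big]+G(w)\vec K.
\]

Let $E(t)=\int e\,dx$. With $r=|x|$,
\[
e=\rho^{-2}\Big[\tfrac14(\tau+r)^2(\psi_t+\psi_r)^2+\tfrac14(\tau-r)^2(\psi_t-\psi_r)^2+\tfrac12K^0\big(|\nabla\psi|^2-\psi_r^2\big)\Big]+G(w)K^0.
\]
The weight $\frac{r^2}{(\tau+r)^2}$ vanishes at $r=0$ and increases with $r$. An integration by parts on each ray therefore gives Hardy's inequality
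\[
\int_0^\tau w^2r^2\,dr=\int_0^\tau\frac{\psi^2}{(\tau-r)^2}\frac{r^2\,dr}{(\tau+r)^2}\le4\int_0^\tau\psi_r^2\frac{r^2\,dr}{(\tau+r)^2}.
\]
It follows that
\begin{equation}\label{coercive}
\tau^{-2}\|\tilde Kw\|_{L^2}^2+\|w\|_{L^2}^2+\tau^2\|w\|_{L^{p+1}}^{p+1}\lesssim E(t).
\end{equation}

Now fix $I=[T,T']\subset[2t_0,T^*)$ with $T'-T\le\min\{T,T^2\}$. For a $1$-Lipschitz function $\phi:\R^3\to I$, let $\Omega_\phi=\{T\le t\le\phi(x)\}$, and define
\[
\mathcal F(\phi)=\int_{\R^3}G(w)\big(K^0-\vec K\cdot\nabla\phi\big)\Big|_{t=\phi(x)}dx,\qquad\E=\sup_{t\in I}E(t)+\sup_\phi\mathcal F(\phi)<\infty.
\]
The integrand is nonnegative. Where $\nabla\phi$ is a unit vector $\omega$, the weight is
\begin{equation}\label{weight}
K^0-\vec K\cdot\omega=|x-\tau\omega|^2.
\end{equation}
Thus $\E$ controls the integral of $|x-\tau\omega|^2|w|^{p+1}$ over the part of any forward or backward light cone that lies above $I$: take for $\phi$ the graph function of the cone, truncated at $T$ and $T'$.

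Both $K$ and $(1,\nabla\phi)$ are future-directed causal vectors, so the dominant energy condition gives $e-j\cdot\nabla\phi\ge G(w)(K^0-\vec K\cdot\nabla\phi)$. Integrating \eqref{identity} over $\Omega_\phi$ and using $p>3$, we find that
\begin{equation}\label{energy}
\max\Big\{\sup_{t\in I}E(t),\,\sup_\phi\mathcal F(\phi)\Big\}\le E(T)+\sup_\phi\bigg|\iint_{\Omega_\phi}\tilde Kw\,\big(\Box w+F(w)\big)\bigg|.
\end{equation}
To justify this at our regularity, apply it to spatial mollifications of $w$ and pass to the limit. No derivative of $w$ appears in $\mathcal F$.

The next lemma combines the devices of \cite{OP,SX} mentioned in the introduction.

\begin{lemma}\label{cut}
Let $z$ be bounded and Lipschitz on $I\times\R^3$. For every $h>0$ and every $\phi$,
\[
\bigg|\iint_{\Omega_\phi}\tilde Kw\,F'(w)z\bigg|\lesssim\E\Big[h^{\frac1a-1}\|z\|_{L^1_tL^\infty_x(I)}+h^{-1}\|z\|_{L^\infty_{t,x}(I)}\Big]+h^{-1}\iint_{I\times\R^3}|w|^{p+1}|Kz|.
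\]
\end{lemma}

\begin{proof}
Write $F=F_1+F_2$ with $F_1(y)=\varphi(y/h)F(y)$. Since $\frac{p-3}2=\frac1a-1$,
\[
|F_1'(y)|\lesssim h^{\frac1a-1}|y|^{\frac{p+1}2},\qquad|F_2(y)|+|yF_2'(y)|\lesssim h^{-1}|y|^{p+1}.
\]
By Cauchy--Schwarz and \eqref{coercive}, $F_1$ contributes the first term. For $F_2$, we integrate the identity
\[
\tilde Kw\,F_2'(w)z=\operatorname{div}_{t,x}\big(F_2(w)zK\big)+\tau\big(2wF_2'(w)-8F_2(w)\big)z-F_2(w)Kz.
\]
The divergence produces boundary terms of size $h^{-1}\|z\|_{L^\infty}[\mathcal F(\phi)+E(T)]$. By \eqref{coercive} and $|I|\le\tau$, the middle term contributes $O(h^{-1}\|z\|_{L^\infty}\E)$. The last term is bounded pointwise.
\end{proof}

We will apply this to pieces of $v$ sorted by frequency and by the time elapsed since they were emitted. For fixed $N$, write $1=\sum_{R\ge1/N}\chi_R$ on $[0,\infty)$, where $R$ is dyadic, $\chi_{1/N}(t)=\varphi(Nt)$, and $\chi_R(t)=\varphi(t/R)-\varphi(2t/R)$ for $R>1/N$.

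\begin{lemma}[Interaction with one wave]\label{waves}
Let $s\ge0$, $\lambda=NR\ge1$, and $N^\sigma\|f\|_{L^q}\le1$. On $I_s=I\cap[s,\infty)$, the wave $z(t)=\chi_R(t-s)N^{-1}U_N(t-s)f$ satisfies
\begin{align}
\|z\|_{L^\infty_{t,x}(I_s)}&\lesssim N^a\lambda^{-\alpha},\label{wave1}\\
\|z\|_{L^1_tL^\infty_x(I_s)}&\lesssim N^{a-1}\lambda^{\frac\eps2}\log(2\lambda),\label{wave2}\\
\iint_{I_s\times\R^3}|w|^{p+1}|Kz|&\lesssim\E N^a\lambda^{\frac{3\eps}2-1}\log(2\lambda).\label{wave3}
\end{align}
\end{lemma}

\begin{proof}
On the support of $\chi_R(t-s)$ we have $\jb{(t-s)N}\sim\lambda$, so \eqref{wave1} follows from \eqref{dispersive}.

The left sides of \eqref{wave2} and \eqref{wave3} are seminorms of $f$. If a seminorm is bounded by both $A_1\|f\|_{L^1}$ and $A_2\|f\|_{L^2}$, then cutting $f$ at a suitable height bounds it by $2A_1^{1-\eps}A_2^\eps\|f\|_{L^q}$. It therefore suffices to prove that
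\begin{align*}
\|z\|_{L^1_tL^\infty_x}&\lesssim\min\Big\{N\|f\|_{L^1},\ N^{-\frac12}\lambda^{\frac12}\log^{\frac12}(2\lambda)\|f\|_{L^2}\Big\},\\
\iint|w|^{p+1}|Kz|&\lesssim\E\min\Big\{N^2\lambda^{-1}\|f\|_{L^1},\ N^{\frac12}\lambda^{\frac12}\log^{\frac12}(2\lambda)\|f\|_{L^2}\Big\}.
\end{align*}
The first line follows from \eqref{dispersive} and \eqref{endpoint}, as $z$ is supported in a time interval of length $2R$. The coefficients of $K$ are $O(\tau^2)$ on the support of $w$, so \eqref{coercive} gives
\begin{equation}\label{crude}
\iint|w|^{p+1}|Kz|\lesssim\E\|\nabla_{t,x}z\|_{L^1_tL^\infty_x}.
\end{equation}
Together with \eqref{endpoint}, this gives the $L^2$ bound in the second line.

For the remaining $L^1$ bound, we may assume by superposition that $f$ is a unit point mass at $y$. Let $\omega=\frac{x-y}{|x-y|}$. By \eqref{weight},
\[
K=|x-\tau\omega|^2\partial_t+\vec K\cdot(\nabla+\omega\partial_t).
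\]
Hence \eqref{kernel} and $|\chi_R'|\lesssim R^{-1}$ show that, on the support of $w$,
\[
|Kz|\lesssim\frac{N^3}\lambda\,\frac{|x-\tau\omega|^2}{\jb{N(t-s-|x-y|)}^{10}}+\frac{N^3}{\lambda^2}\,\tau^2\,\mathbf 1_{0\le t-s\le2R}.
\]
For the first term, foliate $I\times\R^3$ by the cones $t=c+|x-y|$. The integral of $|x-\tau\omega|^2|w|^{p+1}$ over each cone is $O(\E)$, and the integral in $c$ gives a factor $N^{-1}$. By \eqref{coercive}, the second term contributes $O(N^3\lambda^{-2}R\,\E)$. Both contributions are $O(N^2\lambda^{-1}\E)$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flux}]
We aim to show that
\begin{equation}\label{goal}
\sup_\phi\bigg|\iint_{\Omega_\phi}\tilde Kw\,\big(\Box w+F(w)\big)\bigg|\lesssim\eta\,\E.
\end{equation}
By \eqref{w} and Taylor's theorem,
\[
\Box w+F(w)=-F'(w)v+\mathcal R,\qquad|\mathcal R|\lesssim|w|^{p-2}v^2+|w||v|^{p-1}.
\]

We consider $\mathcal R$ first. Using \eqref{v} and distinguishing whether or not $|w|\ge t^{-a}$, we find that
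\[
|\mathcal R|\lesssim\eta\big(t^{-1}|w|^{\frac{p+1}2}+t^{-2}|w|\big).
\]
By \eqref{coercive}, $\mathcal R$ contributes $O(\eta\E\int_I\tau t^{-2}dt)=O(\eta\E)$.

Next, let $z=\sum_{NT\le1}v_N$. By \eqref{gradient} and \eqref{v}, $|z|+T|\nabla_{t,x}z|\lesssim\eta T^{-a}$. Lemma \ref{cut} with $h=T^{-a}$, together with \eqref{crude}, shows that these frequencies contribute $O(\eta\E)$.

For $NT>1$, write $v_N=\sum_Rv_{N,R}$, where
\[
v_{N,R}(t)=\chi_R(t)P_NS(t)(v,\partial_tv)|_{t=0}+\int_0^t\chi_R(t-s)W(t-s)P_N\Box v(s)\,ds.
\]
On $I$, only $R\le4T$ occurs, and only sources at times $s\in[T-2R,T']$ contribute. Let $\nu_{N,R}$ be the $\nu_N$-measure of this set of times. Since $W(0)=0$, we may apply $K$ under the integral sign. By Minkowski's inequality, $v_{N,R}$ then obeys \eqref{wave1}--\eqref{wave3} on $I$, with an additional factor $\nu_{N,R}$.

We apply Lemma \ref{cut} with $h=N^a\lambda^{-a/2}$, where $\lambda=NR$. As $\eps=1-\alpha$ and $\alpha>a>\frac12$, the contribution of $v_{N,R}$ is at most a multiple of
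\[
\E\,\nu_{N,R}\Big[\lambda^{-\frac{\alpha-a}2}+\lambda^{\frac a2-\alpha}+\lambda^{-\frac{\alpha-a}2-(\alpha-\frac12)}\Big]\log(2\lambda)\lesssim\E\,\nu_{N,R}\,\lambda^{-\delta}.
\]
By \eqref{v}, we always have $\nu_{N,R}\lesssim\eta$, and $\nu_{N,R}\lesssim\eta(NT)^{-\eps}$ when $R\le T/4$. The total is therefore
\[
\lesssim\eta\,\E\sum_{NT>1}\big[(NT)^{-\delta}+(NT)^{-\eps}\big]\lesssim\eta\,\E.
\]
This proves \eqref{goal}.

For small $\eta$, estimates \eqref{energy} and \eqref{goal} give $\E\le3E(T)$ and $E(T')\le(1+C\eta)E(T)$. Starting from $2t_0$, we can reach time $t$ with at most $C_*+\log_2(t+2)$ such intervals. We sum the fluxes across the backward cone with vertex $(t,x)$ over these intervals. At the point $(t-r,x+r\omega)$ of that cone, $\nabla\phi=-\omega$, and the weight \eqref{weight} equals $|x+(t+2)\omega|^2$. The proposition follows.
\end{proof}

\section{Proof of Theorem \ref{main}}

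We first turn the flux bound into pointwise decay, in the manner of \cite{BS,Yang}. This gives global existence and scattering. We then obtain uniform bounds by a profile argument in the spirit of \cite{BG,D-besov}.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: decay of $w$.} We keep the notation of Section \ref{conformal} and fix $\gamma\in(a,1)$. We claim that, for $\eta$ sufficiently small,
\begin{equation}\label{pointwise}
\mathcal M(t):=\sup_{2t_0\le s\le t}(s+2)^\gamma\|w(s)\|_{L^\infty}\le C_*\qquad\text{for }2t_0\le t<T^*.
\end{equation}

By \eqref{v}, $|F(v+w)-F(v)|\lesssim|w|^p+\eta s^{-2}|w|$ at time $s$. A sphere of radius $t-s$ meets the ball $\{|y|\le s+1\}$ in area $\lesssim\min\{t-s,s+2\}^2$. For $H$ supported in that ball, \eqref{kirchhoff} thus gives
\[
\|W(t-s)H\|_{L^\infty}\lesssim\tau^{-1}(s+2)^2\|H\|_{L^\infty}.
\]
Let $m(t)=\tau\|w(t)\|_{L^\infty}$. The free wave in \eqref{w} and the sources at times $s\le2t_0$ contribute at most $C_*$ to $m$. Hence
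\begin{equation}\label{m}
m(t)\le C_*+C\eta\int_{2t_0}^t\frac{s+2}{s^2}\,m(s)\,ds+C\tau\sup_{|x|\le\tau-1}\int_0^{t-2t_0}\!\!\int_{S^2}|w(t-r,x+r\omega)|^p\,r\,d\omega\,dr.
\end{equation}

Choose $\vartheta$ slightly larger than $\frac{p-1}{p+1}$, and set $\mu=p-(p+1)\vartheta$ and $\ell=\frac1{1-\vartheta}$. As $\vartheta\downarrow\frac{p-1}{p+1}$, we have $\mu\uparrow1$ and $\ell\downarrow\frac{p+1}2$. We may therefore arrange that
\[
0<\mu<1,\qquad2<\ell<3,\qquad\gamma\mu\ell>1.
\]
Write $|w|^p=(|w|^{p+1})^\vartheta|w|^\mu$. By H\"older's inequality and Proposition \ref{flux}, the last integral in \eqref{m} is at most
\[
C_*\tau^{C\eta}\mathcal M(t)^\mu\bigg(\int_0^t(\tau-r)^{-\gamma\mu\ell}r^{2-\ell}\,dr\int_{S^2}|x+\tau\omega|^{2-2\ell}\,d\omega\bigg)^{1/\ell}.
\]
Splitting at $r=\tau/2$ shows that the radial integral is $O(\tau^{2-\ell})$. The angular integral is $O(\tau^{-2})$. This is clear if $|x|\le\tau/2$, and otherwise the integral equals
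\[
\frac{2\pi}{\tau|x|}\int_{\tau-|x|}^{\tau+|x|}y^{3-2\ell}\,dy,\qquad\text{where }\tau-|x|\ge1.
\]
So the last term in \eqref{m} is at most $C_*\tau^{C\eta}\mathcal M(t)^\mu$, which is nondecreasing in $t$. Gronwall's inequality now gives
\[
m(t)\le C_*\tau^{C\eta}\big(1+\mathcal M(t)^\mu\big),
\]
with a larger constant $C$ that is still independent of $\eta$. If $C\eta\le1-\gamma$, then $\mathcal M\le C_*(1+\mathcal M^\mu)$. As $\mu<1$, this proves \eqref{pointwise}.

\emph{Step 2: global existence and scattering.} Since $w(t)$ is supported in $|x|\le\tau$, we have $\|w_{\le M}\|_{L^\infty}\lesssim\min\{1,(M\tau)^3\}\|w\|_{L^\infty}$. Thus, for $t\ge2t_0$,
\[
g_w(t)\lesssim\tau\|w(t)\|_{L^\infty}^{p-1}\le C_*\tau^{1-\gamma(p-1)}.
\]
This is integrable because $\gamma>a$. As $g_u\lesssim g_v+g_w$, we conclude that $\|u\|_{Z([0,T^*))}<\infty$. Hence $T^*=\infty$ and $u\in X$. By \eqref{embed}, $F(u)\in L^1_t\dot H^{s_c-1}$. The Duhamel formula then shows that $(u,\partial_tu)\in C_t\cH$ and that $u$ scatters in $\cH$.

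\emph{Step 3: uniform bounds.} By Lemma \ref{local} and \eqref{embed}, the bound \eqref{main/bound} follows once $\|u\|_{Z([0,\infty))}$ is bounded in terms of the size of the data. Suppose instead that solutions $u_n$ have data of norm at most $A$ in $\B_q$, while $\|u_n\|_{Z([0,\infty))}\to\infty$. We pass to subsequences freely.

A \emph{frame} is a sequence $(N_n,x_n)\in2^\Z\times\R^3$. To view $u_n$ in this frame is to replace it by $N_n^{-a}u_n(t/N_n,x_n+x/N_n)$, which preserves all our norms. Two frames are \emph{orthogonal} if
\[
|\log(N_n/N_n')|+N_n|x_n-x_n'|\to\infty.
\]
A \emph{profile} is a subsequential weak limit in $\cH$ of the data, viewed in some frame.

Profiles $f^1,\dots,f^J$ arising from pairwise orthogonal frames satisfy
\begin{equation}\label{profiles}
\sum_j\|f^j\|_{\B_q}^2\lesssim A^2.
\end{equation}
Indeed, frames with incomparable scales see different dyadic pieces of the data. Frames with comparable scales see a given dyadic piece on disjoint balls. For these, Fatou's lemma bounds the $\ell^q_j$ sum of the corresponding $L^q$ norms, and hence also the $\ell^2_j$ sum.

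Select frames one at a time, each orthogonal to the previous ones and with a profile whose norm is at least half the supremum available. By \eqref{profiles}, these suprema tend to zero. A diagonal argument gives an at most countable family of frames, with profiles $f^j$, such that every frame orthogonal to all of them has only the zero profile.

Let $U^j$ be the solution with data $f^j$. By Step 2, the small data bound, and \eqref{profiles},
\[
\Sigma:=\sum_j\|U^j\|_{Z([0,\infty))}^{p-1}<\infty.
\]
Choose $T_n$ with $\int_0^{T_n}g_{u_n}=\Sigma+1$, and replace $u_n$ by $u_n^{T_n}$. By Lemma \ref{local}, this sequence is bounded in $X$.

View $u_n$ in any frame that has profile $f$ and in which $N_nT_n\to T_\infty\in[0,\infty]$. The series $\sum_NP_Nu_n$ converges uniformly in $n$ on $\{t\ge c\}$ for each $c>0$. Its terms are uniformly Lipschitz in $n$, by \eqref{gradient} and \eqref{source}. So $u_n$ converges locally uniformly on $(0,\infty)\times\R^3$ along a subsequence. Since $F(u_n)$ is bounded in $L^{2(p-1)/p}_{t,x}$, we may pass to the limit in the Duhamel formula. By uniqueness, the limit is $U^{T_\infty}$, where $U$ is the solution with data $f$.

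Now set
\[
\mathsf g_u(t,x)=\sup_M(t+M^{-1})|u_{\le M}(t,x)|^{p-1},
\]
so that $g_u=\sup_x\mathsf g_u$. The quantity $t\,\mathsf g_u$ is unchanged by a change of frame. Frequencies $M\le M_0$ contribute only $O(M_0+tM_0^2)$ to $\mathsf g_{u_n}$. Hence $\mathsf g_{u_n}\to\mathsf g_{U^{T_\infty}}$ locally uniformly as well.

Fix $\kappa>0$. We claim that there are $J<\infty$ and a compact set $\mathcal Q\subset(0,\infty)\times\R^3$ with the following property: for large $n$, every point at which $t\,\mathsf g_{u_n}>\kappa$ lies in $\mathcal Q$ when viewed in one of the first $J$ frames. Otherwise, a diagonal sequence of such points $(t_n,x_n)$ defines a frame with $N_nt_n\in[1,2)$ that is orthogonal to all the selected frames. Its profile is zero, so $t_n\mathsf g_{u_n}(t_n,x_n)\to0$, a contradiction.

Passing to the limit in each of these $J$ frames, we obtain
\[
\limsup_{n\to\infty}\int_{\{t\le T_n:\ tg_{u_n}>\kappa\}}g_{u_n}\,dt\le\sum_{j\le J}\|U^j\|_{Z([0,\infty))}^{p-1}\le\Sigma.
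\]
On the other hand, \eqref{g} and $a(p-1)=2$ give
\[
\int_{\{tg_{u_n}\le\kappa\}}g_{u_n}\,dt\le\kappa^{1-a}\int_0^\infty(tg_{u_n})^a\,\frac{dt}t\lesssim\kappa^{1-a}\|u_n\|_X^2.
\]
For small $\kappa$, these two bounds contradict the choice of $T_n$. This completes the proof.
\end{proof}

\section{Proof of Theorem \ref{decay}}

With the $Z$ norm under control, the equation may be treated as a linear one, and the argument follows the pattern of \cite{K}.

\begin{proof}[Proof of Theorem \ref{decay}]
Let $A=\|(u_0,u_1)\|_{\B_q}$ and $D=\|u_0\|_{\dot B^2_{1,1}}+\|u_1\|_{\dot B^1_{1,1}}$. We have shown that $\int_0^\infty g_u\le C(A)$. Define
\[
\|f\|_Y=\sum_NN^2\sup_{t>0}\jb{tN}^{-1}\|f_N(t)\|_{L^1}.
\]
By \eqref{para} with $r=1$,
\begin{equation}\label{Y}
\sum_NN\|P_N\V_uf(s)\|_{L^1}\lesssim g_u(s)\sum_{M,N}\min\big\{\tfrac MN,\tfrac NM\big\}\frac{M^2}{\jb{sM}}\|f_M(s)\|_{L^1}\lesssim g_u(s)\|f\|_Y.
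\end{equation}
Together with \eqref{dispersive}, this gives
\[
\|S(t)(u_0,u_1)\|_Y\lesssim D,\qquad\|\D_I\V_uf\|_Y\lesssim\|u\|_{Z(I)}^{p-1}\|f\|_Y.
\]

Divide $[0,\infty)$ into $J(A)$ intervals $I_j=[T_{j-1},T_j)$ such that $\D_{I_j}\V_u$ has norm at most $\frac12$ on both $X$ and $X\cap Y$, the latter with the $Y$ norm. Since $u^{T_j}=u^{T_{j-1}}-\D_{I_j}\V_uu^{T_j}$, we have
\[
u^{T_j}=\sum_{n\ge0}(-\D_{I_j}\V_u)^nu^{T_{j-1}}\quad\text{in }X.
\]
It follows that $\|u^{T_j}\|_Y\le2\|u^{T_{j-1}}\|_Y$, and so $\|u\|_Y\le C(A)D$. By \eqref{Y}, $\|F(u)\|_{L^1_t\dot B^1_{1,1}}\le C(A)D$.

Finally, we split the Duhamel integral at $t/2$. We use \eqref{dispersive} at early times, and \eqref{kirchhoff} and \eqref{g} at late times. This yields
\[
t\|u(t)\|_{L^\infty}\le C(A)D+C\int_{t/2}^tg_u(s)\,s\|u(s)\|_{L^\infty}\,ds.
\]
By \eqref{main/bound}, the function $s\|u(s)\|_{L^\infty}$ is bounded on bounded intervals. Gronwall's inequality completes the proof.
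\end{proof}

\end{document}
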